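\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand\les{\lesssim}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\calH{\mathcal H}
\newcommand\calM{\mathcal M}
\newcommand\bv{\mathbf v}
\newcommand\eps{\epsilon}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{con}{Condition}
\numberwithin{equation}{section}

\begin{document}
\title[Quasilinear wave systems in high dimensions]{Quasilinear wave systems in high dimensions: a bilinear estimate and the optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasilinear wave equations are locally well-posed in $H^s\times H^{s-1}$ for $s>\frac{n+1}2$ in all space dimensions $n\geq5$. The theorem of Smith and Tataru with this exponent covers $3\leq n\leq5$. We allow systems in which each unknown has its own light cone, and for this class we show that the exponent is optimal. Strichartz estimates are replaced by a bilinear estimate, proved by Bejenaru's induction on scales for multilinear restriction.
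\end{abstract}

\maketitle

\section{Introduction}

In \cite{SmTa} Smith and Tataru showed that quasilinear wave equations in three, four and five space dimensions are locally well-posed in $H^s$ for $s>\frac{n+1}2$. Here we reach this exponent in all higher dimensions, extend it to systems with several light cones, and show that for such systems it cannot be lowered.

For $u=(u^1,\dots,u^m):[0,T]\times\R^n\to\R^m$ consider
\begin{equation}\label{QW}
g_I^{\alpha\beta}(u)\,\partial_\alpha\partial_\beta u^I=q_I(u)(\partial u,\partial u),\qquad I=1,\dots,m.
\end{equation}
Here $\partial=(\partial_t,\nabla)$, Greek indices run from $0$ to $n$, and there is no summation in $I$. Each $g_I$ is a smooth real symmetric matrix function on $\R^m$ with $g_I^{00}=-1$ and positive definite spatial block $(g_I^{jk})$. Each $q_I(u)$ is a quadratic form with smooth coefficients. No relation between the metrics and no null condition is assumed. We write $u[t]=(u(t),\partial_tu(t))$ and $\calH^s=H^s\times H^{s-1}$. Data and solutions are called smooth if they belong to every $\calH^k$.

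The energy method gives local well-posedness for $s>\frac n2+1$, see \cite{HKM}. Bahouri and Chemin \cite{BaCh} and Tataru lowered this exponent by means of Strichartz estimates. For a single equation the following is known.

\begin{theo}[\cite{Ta}, \cite{SmTa}]\label{known}
Let $m=1$. Then \eqref{QW} is locally well-posed in $\calH^s$ if

{\rm(a)} $n\geq3$ and $s>\frac n2+\frac23$, or

{\rm(b)} $n\in\{3,4,5\}$ and $s>\frac{n+1}2$.
\end{theo}

Both parts rest on the bound $\partial u\in L^2_tL^\infty_x$. The extra sixth of a derivative in (a) is the loss in the Strichartz estimates for general rough metrics, compare \cite{SmTa-c}. In (b) this loss is removed with the help of a cancellation in the curvature, see also \cite{KlRo,Wa}. The cancellation holds because $g(u)$ solves a wave equation for the metric $g(u)$ itself. Part (b) is optimal for $n=3$ by \cite{Li}. Lower exponents are known for equations with null structure, see \cite{AIT}.

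This leaves two questions. Can $\frac{n+1}2$ be reached when $n\geq6$? What is the right exponent when the metrics $g_I$ differ, so that the cancellation is not available? To our knowledge, $\frac n2+\frac23$ is the best exponent proved so far in either case. Our main result is the following.

\begin{theo}\label{main}
Let $n\geq5$, $s>\frac{n+1}2$ and $R>0$. There are $T,C>0$ with the following properties.

{\rm(i)} Smooth data with $\|u[0]\|_{\calH^s}<R$ have a smooth solution of \eqref{QW} on $[0,T]$, and
\[
\sup_{[0,T]}\|u[t]\|_{\calH^s}\leq C\|u[0]\|_{\calH^s}.
\]

{\rm(ii)} Any two such solutions satisfy
\[
\sup_{[0,T]}\|u[t]-\tilde u[t]\|_{\calH^{s-1}}\leq C\|u[0]-\tilde u[0]\|_{\calH^{s-1}}.
\]

{\rm(iii)} The solution map has a unique continuous extension from the open ball of radius $R$ in $\calH^s$ to $C([0,T];\calH^s)$. Its values solve \eqref{QW} and obey the estimates above.
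\end{theo}

For the class \eqref{QW} this range of $s$ is exact.

\begin{theo}\label{sharp}
Let $n\geq2$, $s\leq\frac{n+1}2$ and $0<\delta<1$. The system
\begin{equation}\label{ex}
\partial_t^2u^1-\tfrac14\Delta u^1=0,\qquad \partial_t^2u^2-\Delta u^2=\partial_tu^1\,\partial_tu^2
\end{equation}
has a smooth solution with $\|u[0]\|_{\calH^s}\leq\delta$ and $\|u[\delta]\|_{\calH^s}\geq\delta^{-1}$.
\end{theo}

We do not prove that $\partial u\in L^2_tL^\infty_x$, and rough solutions are shown to be unique only as limits of smooth ones. We do not claim optimality for a single equation, and we do not treat $n\leq4$.

The energy estimates use $\partial u$ only when it multiplies another wave. We therefore estimate this product directly, for metrics of the following kind. Let $S=[0,T]\times\R^n$ with $T\leq1$.

\begin{con}\label{C}
The real symmetric matrix $G=(G^{\alpha\beta})$ is $C^1$ on $S$ with bounded derivatives, $G^{00}=-1$, and
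\[
|G|\leq M,\qquad G^{jk}\xi_j\xi_k\geq M^{-1}|\xi|^2,\qquad |G(t,x)-G(t',x')|\leq M|(t,x)-(t',x')|^{\frac12}.
\]
\end{con}

Our constants depend on $M$ but not on $\|\partial G\|_{L^\infty}$. For dyadic $\lambda\geq1$ we say that $v\in C^2([0,T];L^2)$ has frequency $\lambda$ if its spatial Fourier transform is supported in $\{\lambda/2\leq|\xi|\leq2\lambda\}$, or in $\{|\xi|\leq2\}$ when $\lambda=1$. We then write $\bv=(v,\lambda^{-1}\partial_tv)$. With $f^h(t,x)=f(t,x-h)$ and $\Box_G=G^{\alpha\beta}\partial_\alpha\partial_\beta$, set
\begin{align*}
\|f\|_{Y(G)}&=\sup_{h\in\R^n}\big\||\partial G|^h f\big\|_{L^2(S)},\\
\|v\|_{X_\lambda(G)}&=\|\bv\|_{L^\infty_tL^2_x}+\lambda^{-1}\|\Box_Gv\|_{L^2(S)}+\|\bv\|_{Y(G)}.
\end{align*}

\begin{theo}\label{bil}
Let $n\geq5$ and $\eps>0$, and let $G_1,G_2$ satisfy Condition \ref{C}. If $v_1,v_2$ have frequencies $\mu\leq\lambda$ respectively, then
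\begin{equation}\label{BE}
\big\||\bv_1||\bv_2|\big\|_{L^2(S)}\leq C(n,M,\eps)\,\mu^{\frac{n-1}2+\eps}\,\|v_1\|_{X_\mu(G_1)}\|v_2\|_{X_\lambda(G_2)}.
\end{equation}
\end{theo}

Since $G_1$ and $G_2$ are unrelated, \eqref{BE} also holds after translating one of the two factors. When $G=g_I(u)$, the $Y(G)$ norm is itself a bilinear expression of this type. The resulting loop closes for $s>\frac{n+1}2$.

The proof of Theorem \ref{bil} follows Bejenaru's proof \cite{Be} of the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}, which in turn builds on Guth \cite{Gu}. We take two ideas from \cite{Be}. The first is that one needs to know very little about the evolution. A commutator with a position weight shows that mass with frequencies in a small cap stays in a tube, and the discrete Loomis-Whitney inequality then carries the estimate from one scale to the next. The second is that small Fourier support can be kept through the induction and used only at the bottom scale. This gives the factor $\mu^{\frac{n-1}2}$, as in the case $k=2$ of \cite[Theorem 1.3]{Be}. Neither idea requires a parametrix or control of the geodesics.

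Waves whose velocities differ by $\theta$ contribute $\theta^{n-3}\mu^{n-1}$ to the square of \eqref{BE}. We lose a factor $\theta^{-2}$ by working on time intervals on which the metrics vary by $O(\theta)$. This is the source of the condition $n\geq5$.

Several other ingredients have earlier sources. Bilinear estimates take over the role of Strichartz estimates in the work of Klainerman, Rodnianski and Szeftel \cite{KRS} on the Einstein equations. They do so too in the work of Ifrim and Tataru \cite{IfTa} on quasilinear Schr\"odinger flows, where they are derived from conservation laws in the manner of \cite{PlVe}. Bilinear estimates for rough coefficients are proved with wave packets in \cite{KST,ScTa}. Time intervals whose length depends on the angle appear in \cite{SmSo}, and the decomposition by angular separation goes back to \cite{TVV}.

\section{Notation and phase-space localization}

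\subsection{Notation}
Until the end of Section \ref{IND}, implicit constants depend on $n$, $M$ and the indicated parameters. We write $\|\cdot\|_2$ for the norm of $L^2(S)$, and $\Phi_\lambda(x)=\lambda^n\la\lambda x\ra^{-n-1}$. Convolutions and Fourier multipliers act in $x$.

The seminorm $Y(G)$ is translation invariant and monotone in $|f|$. By the fundamental theorem of calculus and Minkowski's inequality,
\begin{equation}\label{Y}
\big\||G^h-G^{h'}|f^{h''}\big\|_2\leq|h-h'|\,\|f\|_{Y(G)},\qquad \|\Phi_\lambda*|f|\|_{Y(G)}\les\|f\|_{Y(G)}.
\end{equation}
We need the discrete Loomis-Whitney inequality only in the plane. For $b_1,b_2\geq0$ it reads
\begin{equation}\label{LW}
\sum_{(i,k)\in\Z^2}b_1(k)\,b_2(k-i)\leq\|b_1\|_{l^1(\Z)}\|b_2\|_{l^1(\Z)}.
\end{equation}

The energy estimate for a real function $v$ of frequency $\lambda$ is
\begin{equation}\label{en}
\|\bv\|_{L^\infty L^2}\les\|\bv(0)\|_{L^2}+T^{\frac14}\|v\|_{X_\lambda(G)}.
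\end{equation}
Indeed, $\mathcal E(t)=\int|\partial_tv|^2+G^{jk}\partial_jv\,\partial_kv+|v|^2\,dx$ is comparable to $\lambda^2\|\bv(t)\|_{L^2}^2$, and
\[
|\mathcal E'|\les\int\big(|\Box_Gv|+|\partial G||\partial v|+|v|\big)|\partial v|\,dx .
\]
Since $|\partial v|\les\lambda\Phi_\lambda*|\bv|$, the time integral of the right side is $O(T^{1/2}\lambda^2\|v\|^2_{X_\lambda(G)})$. The constant in \eqref{en} depends only on the first two bounds in Condition \ref{C}.

\subsection{Half-waves}
Fix $\lambda\geq2$. Let $\Gamma$ range over the compact convex set of matrices with $\Gamma^{00}=-1$ that obey the first two bounds in Condition \ref{C}. For a smooth function $p(\Gamma,\xi)$ with compact support in $\xi$, put
\[
\Op(p)f(t,x)=\int\lambda^n\,\check p(G(t,x),\lambda y)\,f(t,x-y)\,dy,
\]
where $\check p$ is the inverse Fourier transform in $\xi$. This is the operator with symbol $p(G(t,x),\xi/\lambda)$. We have $|\Op(p)f|\les\Phi_\lambda*|f|$ and
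\begin{multline}\label{calc}
\|(\Op(p)\Op(p')-\Op(pp'))f\|_2+\|(\Op(p)^*-\Op(\bar p))f\|_2\\
+\lambda^{-1}\|[\partial_t,\Op(p)]f\|_2\les\lambda^{-1}\|f\|_{Y(G)}.
\end{multline}
The first two operators vanish once $G(t,x-y)$ is replaced by $G(t,x)$ in their kernels. By \eqref{Y} this replacement costs $|y|\,\|f\|_{Y(G)}$, and the kernels decay rapidly in $\lambda y$. The kernel of the third operator contains a factor $\partial_tG$.

Let $b=(\Gamma^{0j})$ and $H=(\Gamma^{jk})+b\otimes b$. The characteristic roots are
\[
a_\pm(\Gamma,\xi)=-b\cdot\xi\pm(H\xi\cdot\xi)^{\frac12}.
\]
The velocity $\nabla_\xi a_\pm=-b\pm H\xi/(H\xi\cdot\xi)^{1/2}$ parametrizes an ellipsoid, and for unit vectors $\omega,\omega'$
\begin{equation}\label{bilip}
|\nabla_\xi a_\pm(\Gamma,\omega)-\nabla_\xi a_\pm(\Gamma,\omega')|\approx|\omega-\omega'|.
\end{equation}

For $j=0,1,2$ fix a smooth cutoff $\zeta_j$ which equals $1$ on $\{\frac1{j+2}\leq|\xi|\leq j+2\}$ and is supported in $\{\frac1{j+3}\leq|\xi|\leq j+3\}$. Let $B_\pm=\lambda\Op(\zeta_2a_\pm)$ and $A_\pm=\frac12(B_\pm+B_\pm^*)$. Omitting $t$ and the sign, the self-adjoint operator $A$ is given by
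\begin{equation}\label{ker}
Af(x)=\int\mathcal K(x,y)f(x-y)\,dy,\qquad \mathcal K(x,y)=\tfrac12k(G(x),y)+\tfrac12k(G(x-y),y),
\end{equation}
where $k(\Gamma,y)=\lambda^{n+1}(\zeta_2a)^\vee(\Gamma,\lambda y)$.

\begin{lema}\label{half}
Let $v$ have frequency $\lambda\geq2$ and $\|v\|_{X_\lambda(G)}\leq1$. There are $w_+,w_-$ and $r$ such that
\begin{gather}
\|w_\pm\|_{L^\infty L^2}+\|w_\pm\|_{Y(G)}+\|(\partial_t+iA_\pm)w_\pm\|_2\les1,\label{hw}\\
|\bv|\les\sum_\pm\Phi_\lambda*|\zeta_1(D/\lambda)w_\pm|+|r|,\qquad\|r\|_2\les\lambda^{-1},\label{rec}
\end{gather}
and $\hat r$ is supported in $\{|\xi|\leq3\lambda\}$.
\end{lema}

\begin{proof}
Set $w_\pm=\lambda^{-1}(\partial_t+iB_\mp)v$. Since $a_++a_-=-2b\cdot\xi$ and $a_+a_-=-\Gamma^{jk}\xi_j\xi_k$, \eqref{calc} gives
\[
\|(\partial_t+iB_\pm)(\partial_t+iB_\mp)v+\Box_Gv\|_2\les\lambda .
\]
Also $\|w_\pm\|_{Y(G)}\les1$ by \eqref{Y}, so $\|(A_\pm-B_\pm)w_\pm\|_2\les1$ by \eqref{calc}. This proves \eqref{hw}.

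Next, $(w_+,w_-)=\Op(p_0)\bv$, where the matrix $p_0$ has rows $\zeta_2\cdot(ia_\mp,1)$. It is invertible on the support of $\zeta_0$. With $p=\zeta_0p_0^{-1}$, \eqref{calc} gives $\bv=\Op(p)(w_+,w_-)+r_0$ with $\|r_0\|_2\les\lambda^{-1}$. Apply $\zeta_0(D/\lambda)$ to this identity and use $\Op(p)=\Op(p)\zeta_1(D/\lambda)$.
\end{proof}

A function satisfying \eqref{hw} for one of the two signs will be called a half-wave. We drop the sign from now on.

\subsection{Angular localization}
Let $0<\theta\leq1$. A \emph{$\theta$-family} is a collection of smooth functions $\psi_\kappa$ on the unit sphere, with centers $\omega_\kappa$, such that $\psi_\kappa$ is supported within $O(\theta)$ of $\omega_\kappa$, $|\nabla^j\psi_\kappa|\les_j\theta^{-j}$, and each cap of radius $\theta$ contains $\omega_\kappa$ for only $O(1)$ indices $\kappa$.

Put $\chi_\kappa(\xi)=\zeta_1(\xi/\lambda)\psi_\kappa(\xi/|\xi|)$. Let $\tilde\chi_\kappa$ be a multiplier of the same kind, built from $\zeta_2$ and a larger cap, which equals $1$ on the support of $\chi_\kappa$. For every function $f$ on $\R^n$ and every $N$,
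\begin{equation}\label{CS}
\sum_\kappa\Big|\int\check\chi_\kappa(h)f(h)\,dh\Big|^2\les_N\lambda^n\theta^{n-1}\int\la\lambda\theta h\ra^{-N}|f(h)|^2\,dh,
\end{equation}
and the same holds for $\tilde\chi_\kappa$. To see this, take $N$ divisible by $4$ and write $f=\la\lambda\theta h\ra^{N/2}f_0$. The integral on the left is the pairing of $\check f_0$ with $(1-\lambda^2\theta^2\Delta)^{N/4}\chi_\kappa$. These functions are bounded, and their supports have measure $O(\lambda^n\theta^{n-1})$ and bounded overlap. Now use the Cauchy-Schwarz inequality and Plancherel's theorem.

\begin{lema}\label{ang}
Let $w$ be a half-wave, $w_\kappa=\chi_\kappa(D)w$ and $F_\kappa=(\partial_t+iA)w_\kappa$. Then
\[
\sup_t\sum_\kappa\|w_\kappa(t)\|_{L^2}^2\les1,\qquad\sum_\kappa\|F_\kappa\|_2^2\les\theta^{-3}.
\]
\end{lema}

\begin{proof}
The first bound and the contribution of $\chi_\kappa(D)(\partial_t+iA)w$ follow from Plancherel's theorem. For the commutator we have
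\begin{gather*}
[\chi_\kappa(D),A]w(x)=\int\check\chi_\kappa(h)f_h(x)\,dh,\\
f_h(x)=\int\big(\mathcal K(x-h,y)-\mathcal K(x,y)\big)w(x-h-y)\,dy .
\end{gather*}
By \eqref{ker} and \eqref{Y}, $\|f_h\|_2\les\lambda|h|$. Apply \eqref{CS} for each $(t,x)$ and integrate over $S$:
\[
\sum_\kappa\|[\chi_\kappa(D),A]w\|_2^2\les\lambda^n\theta^{n-1}\int\la\lambda\theta h\ra^{-n-3}\lambda^2|h|^2\,dh\les\theta^{-3}.\qedhere
\]
\end{proof}

\section{The induction argument for Theorem \ref{bil}}\label{IND}

Normalize both norms on the right of \eqref{BE} to be $1$. The case $\mu=1$ follows from Bernstein's inequality, so let $\mu\geq2$ and apply Lemma \ref{half} to $v_1$ and $v_2$. The remainders contribute $O(\mu^{\frac n2-1})$. Indeed, $\|r_1\|_{L^2L^\infty}\les\mu^{\frac n2-1}$, and $r_2$ is multiplied by a function of size $O(\mu^{n/2})$.

The hypotheses are preserved when one wave is translated together with its metric. By Minkowski's inequality it therefore suffices to prove
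\begin{equation}\label{goal}
\|\zeta_1(D/\mu)w_1\cdot\zeta_1(D/\lambda)w_2\|_2\les_\eps\mu^{\frac{n-1}2+\eps}
\end{equation}
for half-waves $w_1$ and $w_2$ associated with $(G_1,\mu)$ and $(G_2,\lambda)$.

We only use angles with $\mu\theta^4\geq1$. Given $\theta$, let $J\subset[0,T]$ be a half-open interval of length at most $\theta^2$ with left endpoint $t_0$. Let $Q\subset\R^n$ be a cube of side $\ell=\theta^2$ with center $x_Q$. Fix $0\leq\varphi\leq1$, equal to $1$ on $3Q$ and supported in $4Q$, with $|\nabla^j\varphi|\les\ell^{-j}$. Let $\Omega(x)=\la(x-x_Q)/\ell\ra^{-n-1}$. To a piece $f=w_\kappa$ of a half-wave we attach a frozen velocity, a source density and a mass:
\begin{equation}\label{data}
\begin{gathered}
V=\nabla_\xi a(G(t_0,x_Q),\omega_\kappa),\qquad\sigma=\Omega\,(\ell^{-1}|f|^2+\ell|F_\kappa|^2),\\
\calM=\int\varphi|f(t_0)|^2\,dx+\int_J\int\sigma\,dx\,dt .
\end{gathered}
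\end{equation}

\subsection{Propagation of mass}
The next lemma plays the role of the commutator identity in \cite[Section 2.1]{Be}. It is stated for the frequency $\lambda$ and applies equally to $\mu$.

\begin{lema}\label{prop}
Let $e$ be a unit vector, $l\in\R$, $L\geq(\lambda\theta)^{-1}$ and
\[
\eta(t,x)=\big\la L^{-1}e\cdot(x-(t-t_0)V)-l\big\ra^{-2}.
\]
If $t_1,t_2\in J$ and $0\leq t_2-t_1\leq L/\theta$, then
\[
\int\varphi\eta|f|^2(t_2)\,dx\les\int\varphi\eta|f|^2(t_1)\,dx+\int_{t_1}^{t_2}\int\eta\sigma\,dx\,dt .
\]
\end{lema}

\begin{proof}
Let $\Theta=\varphi\eta$ and $d=(\lambda\theta)^{-1}$, so that $d\leq\min(L,\ell)$. All errors will be measured by the weight
\[
W=\theta L^{-1}\varphi\eta+\ell^{-1}\Omega\eta .
\]
We have $|\nabla^j\eta|\les L^{-j}\eta$ and $\lambda^{-1}=\theta d$. Hence
\begin{equation}\label{W1}
\theta|\nabla\Theta|+\lambda^{-1}|\nabla^2\Theta|\les W.
\end{equation}
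Moreover $|\varphi(x)-\varphi(x')|\les\ell^{-1}|x-x'|\la(x-x')/\ell\ra^{n+1}\Omega(x')$, and therefore
\begin{equation}\label{W2}
W(t,x)\les\la(x-x')/d\ra^{n+4}\,W(t,x').
\end{equation}
Call $\Psi\geq0$ an averaging kernel if $\int\Psi(y)\la y/d\ra^{n+4}dy\les1$. For such a kernel, \eqref{W2} gives
\begin{equation}\label{W3}
\int W|f|\,(\Psi*|f|)\,dx\les\int W|f|^2\,dx.
\end{equation}

Since $A$ is self-adjoint,
\begin{equation}\label{flux}
\frac d{dt}\int\Theta|f|^2=\int\partial_t\Theta\,|f|^2+\la i[A,\Theta]f,f\ra+2\,\mathrm{Re}\la F_\kappa,\Theta f\ra .
\end{equation}
The last term is $O(\int\eta\sigma)$. We analyze
\[
i[A,\Theta]f(x)=i\int\mathcal K(x,y)\big(\Theta(x-y)-\Theta(x)\big)f(x-y)\,dy
\]
in three steps. Each produces an error $O(W\cdot\Psi*|f|)$ with an averaging kernel $\Psi$.

First replace $\Theta(x-y)-\Theta(x)$ by $-y\cdot\nabla\Theta(x)$. By \eqref{W1} and \eqref{W2}, the Taylor remainder is $O(\lambda|y|^2\la y/d\ra^{n+4}W(x))$, while $|\mathcal K|\les_N\lambda^{n+1}\la\lambda y\ra^{-N}$.

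Next replace $\mathcal K(x,y)$ by $k(G(x),y)$. The H\"older bound on $G$ makes the error $O(\lambda^{-1/2}|\nabla\Theta|\,\Psi*|f|)$, and $\lambda^{-1/2}\leq\theta$. What remains is $\nabla\Theta\cdot\Op(\nabla_\xi(\zeta_2a))f$.

Finally let $V(t,x)=\nabla_\xi a(G(t,x),\omega_\kappa)$. The difference $\Op(\nabla_\xi(\zeta_2a))f-V(t,x)f$ is obtained by applying to $f$ the symbol
\[
\big(\nabla_\xi a(G(t,x),\xi)-V(t,x)\big)\tilde\chi_\kappa(\xi).
\]
This is $\theta$ times a bump function adapted to a box with one side $\lambda$ along $\omega_\kappa$ and $n-1$ sides $\lambda\theta$. Its kernel is bounded by $\theta\Psi$, where $\Psi(y)=C_N\lambda^n\theta^{n-1}\la\lambda\omega_\kappa\cdot y\ra^{-N}\la\lambda\theta y\ra^{-N}$.

By \eqref{W3}, the first two terms on the right of \eqref{flux} add up to
\[
\int\big(\partial_t\Theta+V(t,x)\cdot\nabla\Theta\big)|f|^2+O\Big(\int W|f|^2\Big).
\]
Now $\partial_t\eta+V\cdot\nabla\eta=0$, and $|V(t,x)-V|\les\theta$ on $J\times4Q$ by Condition \ref{C}. So $|\partial_t\Theta+V(t,x)\cdot\nabla\Theta|\les W$. Altogether
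\[
\frac d{dt}\int\Theta|f|^2\les\frac\theta L\int\Theta|f|^2+\int\eta\sigma,
\]
and Gronwall's inequality applies.
\end{proof}

\subsection{Passing from one scale to the next}
Let $f_1=w_{1,\kappa}$ and $f_2=w_{2,\kappa'}$, with $V_j,\sigma_j,\calM_j$ as in \eqref{data}.

\begin{lema}\label{trans}
Let $K$ be an integer, sufficiently large in terms of $\eps,n,M$. If $K\theta\leq|V_2-V_1|\leq6K\theta$, then
\[
\int_J\iint\frac{\varphi(x)|f_1(t,x)|^2\,\varphi(x')|f_2(t,x')|^2}{\la\mu\theta(x-x')\ra^2}\,dx\,dx'\,dt\les_K\frac{\mu^\eps}{\mu\theta^2}\,\calM_1\calM_2 .
\]
\end{lema}

\begin{proof}
Let $\gamma=|V_2-V_1|$, $e=(V_2-V_1)/\gamma$ and $L_0=(\mu\theta)^{-1}$. For $L\geq L_0$ and $l\in\Z$ put
\[
\eta^j_{L,l}(t,x)=\big\la L^{-1}e\cdot(x-(t-t_0)V_j)-l\big\ra^{-2}.
\]
A cell of scale $L$ is a pair $q=(i,k)\in\Z^2$ such that $t_q=t_0+iL/\gamma$ lies in $J$. It carries the interval $J_q=J\cap[t_q,t_q+L/\gamma)$ and the two projections
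\[
\pi_1q=k,\qquad\pi_2q=k-i.
\]
For $t\in J_q$ the weights $\eta^1_{L,\pi_1q}$ and $\eta^2_{L,\pi_2q}$ are comparable. Define
\[
E_j(q)=\int\varphi\,\eta^j_{L,\pi_jq}|f_j|^2(t_q)\,dx+\int_{J_q}\int\eta^j_{L,\pi_jq}\sigma_j\,dx\,dt,\qquad\mathcal A(L)=\sum_qE_1(q)E_2(q),
\]
where the sum runs over all cells of scale $L$. We claim that
\begin{equation}\label{step}
\mathcal A(L)\leq C_*\mathcal A(KL),\qquad\text{with $C_*\geq1$ independent of $K$.}
\end{equation}

Fix a cell $q'$ of scale $KL$. Its children are the cells $(i,k)$ of scale $L$ with $(\lfloor i/K\rfloor,\lfloor k/K\rfloor)=q'$. For $|l-K\pi_jq'|\leq K$ let
\[
b_j(l)=\int\varphi\,\eta^j_{L,l}|f_j|^2(t_{q'})\,dx+\int_{J_{q'}}\int\eta^j_{L,l}\sigma_j\,dx\,dt,
\]
and let $b_j(l)=0$ otherwise. Since $|J_{q'}|\leq KL/\gamma\leq L/\theta$, Lemma \ref{prop} gives $E_j(q)\les b_j(\pi_jq)$ for every child $q$. Furthermore,
\[
\sum_{|l-Kl'|\leq K}\eta^j_{L,l}\les\eta^j_{KL,l'}
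\]
uniformly in $K$, so $\|b_j\|_{l^1}\les E_j(q')$. By \eqref{LW}, the sum of $E_1(q)E_2(q)$ over the children is $O(E_1(q')E_2(q'))$. Summing over $q'$ proves \eqref{step}.

Once $L\geq\gamma\theta^2$, only cells with $i=0$ occur, and then $\mathcal A(L)\les\calM_1\calM_2$. As $\gamma\theta^2/L_0\leq6K\mu$, this scale is reached from $L_0$ in at most $3+\log\mu/\log K$ steps. If $K^\eps\geq C_*$, we obtain $\mathcal A(L_0)\les\mu^\eps\calM_1\calM_2$.

It remains to examine the bottom scale. For $t\in J$, summing over the cells $q$ of scale $L_0$ with $t\in J_q$,
\[
\la\mu\theta(x-x')\ra^{-2}\les\sum_q\eta^1_{L_0,\pi_1q}(t,x)\,\eta^2_{L_0,\pi_2q}(t,x').
\]
One more application of Lemma \ref{prop}, on each $J_q$, bounds the integral in the statement by $C(L_0/\gamma)\mathcal A(L_0)$. Finally, $L_0/\gamma\leq(\mu\theta^2)^{-1}$.
\end{proof}

\subsection{Summing over the angles}
We now prove \eqref{goal}. Fix $K$ as in Lemma \ref{trans}. Constants in this subsection may depend on $K$, except where $K$ is displayed.

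Let $\theta_i=2^{-i}$ for $0\leq i\leq i_*$, where $i_*$ is the largest index with $\theta_{i_*}\geq\mu^{-\frac1{n-1}}$. Since $n\geq5$, we have $\mu\theta_i^4\geq1$. For each $i$ choose a $\theta_i$-family $\{\psi_\tau\}$ which is a partition of unity. Call a pair $(\tau,\tau')$ of level $i$ \emph{close at} $(t,x)$ if
\[
|\nabla_\xi a_1(G_1(t,x),\omega_\tau)-\nabla_\xi a_2(G_2(t,x),\omega_{\tau'})|\leq4K\theta_i,
\]
where $a_j$ is the root belonging to $w_j$. Let $Z_i(t,x)$ be the sum of $w_{1,\tau}w_{2,\tau'}$ over the pairs of level $i$ that are close at $(t,x)$. For large $K$ all pairs of level $0$ are close, so $Z_0$ is the product in \eqref{goal}.

By \eqref{bilip}, each index belongs to $O(1)$ close pairs. Thus \eqref{CS} gives
\[
|Z_{i_*}|^2\les\sum_\tau|w_{1,\tau}|^2\sum_{\tau'}|w_{2,\tau'}|^2\les\mu^n\theta_{i_*}^{n-1}\sum_{\tau'}|w_{2,\tau'}|^2,
\]
and so $\|Z_{i_*}\|_2^2\les\mu^{n-1}$. It remains to show, for $i<i_*$ and $\theta=\theta_i$, that
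\begin{equation}\label{diff}
\|Z_i-Z_{i+1}\|_2^2\les\mu^{n-1+\eps}\theta^{n-5}+1.
\end{equation}
As $n\geq5$ and $i_*\les\log\mu$, this implies \eqref{goal}.

The nonzero products $\psi_\kappa=\psi_\tau\psi_\upsilon$, with $\tau$ of level $i$ and $\upsilon$ of level $i+1$, form a $\theta$-family with centers $\omega_\kappa=\omega_\upsilon$. We have
\[
Z_i-Z_{i+1}=\sum_{\kappa,\kappa'}\big(1_{(\tau,\tau')\text{ close}}-1_{(\upsilon,\upsilon')\text{ close}}\big)\,w_{1,\kappa}w_{2,\kappa'} .
\]
The velocities at $\omega_\tau$ and $\omega_\upsilon$ differ by at most $C\theta$, with $C$ independent of $K$. For large $K$, a coefficient is therefore nonzero only if the velocities at $\omega_\kappa$ and $\omega_{\kappa'}$ are at a distance between $2K\theta$ and $5K\theta$.

Partition $[0,T)$ into at most $\theta^{-2}$ intervals $J$, and $\R^n$ into cubes $Q$, of the sizes fixed above. On $J\times Q$ the metrics vary by $O(\theta)$, uniformly in $K$. Hence on this set
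\[
|Z_i-Z_{i+1}|\leq\sum_{(\kappa,\kappa')\in\mathcal P}|w_{1,\kappa}||w_{2,\kappa'}|,
\]
where $\mathcal P=\mathcal P(J,Q)$ consists of the pairs whose frozen velocities satisfy the hypothesis of Lemma \ref{trans}. By \eqref{bilip}, each index belongs to $O(1)$ pairs of $\mathcal P$.

We now use the small Fourier support of $w_{1,\kappa}$. Apply \eqref{CS} with $N=4n$ to $w_{1,\kappa}=\tilde\chi_\kappa(D)w_{1,\kappa}$. If $x\in Q$ and $x'\notin3Q$, then $\mu\theta|x-x'|\geq\mu\theta^3\geq\mu^{1/4}$. So for $x\in Q$
\begin{gather*}
|w_{1,\kappa}(t,x)|\les U_\kappa(t,x)+\|w_{1,\kappa}(t)\|_{L^2},\\
U_\kappa(t,x)^2=\mu^n\theta^{n-1}\int\frac{\varphi(x')|w_{1,\kappa}(t,x')|^2}{\la\mu\theta(x-x')\ra^2}\,dx' .
\end{gather*}
The terms $\|w_{1,\kappa}(t)\|_{L^2}$ contribute at most $C(\sum_{\kappa'}|w_{2,\kappa'}|^2)^{1/2}$ pointwise, which accounts for the $1$ in \eqref{diff}. For the other terms, Lemma \ref{trans} gives
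\[
\|U_\kappa w_{2,\kappa'}\|_{L^2(J\times Q)}^2\les\mu^{n-1+\eps}\theta^{n-3}\calM_{1,\kappa}(J,Q)\,\calM_{2,\kappa'}(J,Q).
\]
We sum over $\mathcal P$ by the triangle and Cauchy-Schwarz inequalities, and then sum the squares over $Q$ and $J$. The total is at most
\[
C\mu^{n-1+\eps}\theta^{n-3}\sum_J\calM_1(J)\calM_2(J),\qquad\calM_j(J)=\sum_{Q,\kappa}\calM_{j,\kappa}(J,Q).
\]
By Lemma \ref{ang}, $\calM_j(J)\les1+s_j(J)$, where
\[
s_j(J)=\theta^2\sum_\kappa\|F_{j,\kappa}\|^2_{L^2(J\times\R^n)},\qquad\sum_Js_j(J)\les\theta^{-1}.
\]
Therefore $\sum_J\calM_1(J)\calM_2(J)\les\theta^{-2}$. This proves \eqref{diff}, and with it Theorem \ref{bil}. \qed

\section{The bootstrap argument for Theorem \ref{main}}

Fix $0<\eps\leq\frac14$ with $3\eps\leq s-\frac{n+1}2$. Let $f=\sum_{\lambda\geq1}f_\lambda$, $f_\lambda=P_\lambda f$, be a Littlewood-Paley decomposition in which $f_\lambda$ has frequency $\lambda$. Let $u,\tilde u$ be smooth solutions on $[0,T]$ with $T\leq1$. We treat two cases together:
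\[
\text{(A)}\quad z=v=u;\qquad\qquad\text{(B)}\quad z=(u,\tilde u),\quad v=u-\tilde u .
\]
The components $u^I_\lambda$ and $v^I_\lambda$ are measured in $X_\lambda(g_I(u))$, and $\tilde u^I_\lambda$ is measured in $X_\lambda(g_I(\tilde u))$. We write $\|v_\lambda\|_X$ and $\|z_\lambda\|_X$ for the sums of these norms over the components.

A \emph{weight} is a sequence $(\rho_\lambda)$ with $\rho_1=1$ and $2^{s-1}\leq\rho_{2\lambda}/\rho_\lambda\leq2^{s+2}$. Set
\[
\|v\|_\rho^2=\sum_\lambda\rho_\lambda^2\|v_\lambda\|_X^2,\qquad\|v[0]\|_\rho^2=\sum_\lambda\rho_\lambda^2\|\bv_\lambda(0)\|_{L^2}^2 .
\]
When $\rho_\lambda=\lambda^r$ we write $\|v\|_{X^r}$. This norm controls $\sup_t\|v[t]\|_{\calH^r}$, and in this case $\|v[0]\|_\rho\approx\|v[0]\|_{\calH^r}$. For smooth solutions $\|v\|_\rho$ is finite, depends continuously on $T$, and is comparable to $\|v[0]\|_\rho$ in the limit $T\to0$.

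\subsection{The nonlinear estimates}
Assume that $\|z\|_{X^s}\leq R_1$, and let implicit constants depend on $R_1$. Bernstein's inequality gives $\|\mathbf z_\lambda\|_{L^\infty}\les\lambda^{-\frac12-3\eps}$. So $z$ is bounded and H\"older continuous of order $\frac12$ in $(t,x)$, and all the metrics satisfy Condition \ref{C} with $M=M(R_1)$.

Put $v_\lambda^\sharp=\Phi_\lambda*|\bv_\lambda|$, and define $z_\lambda^\sharp$ in the same way. Then $|\nabla^jv_\lambda|\les\lambda^jv^\sharp_\lambda$ and $|\nabla^j\partial v_\lambda|\les\lambda^{j+1}v^\sharp_\lambda$. Let
\[
B(\nu,\mu)=\sup_h\|(z_\nu^\sharp)^h\,v_\mu^\sharp\|_2 .
\]
Up to the factor $\|z_\nu\|_X\|v_\mu\|_X$, Theorem \ref{bil} and Minkowski's inequality bound this by $\min(\nu,\mu)^{\frac{n-1}2+\eps}$. Bernstein's inequality bounds it by $T^{\frac12}\min(\nu,\mu)^{\frac n2}$. Taking the geometric mean with exponents $1-2\eps$ and $2\eps$, we get
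\begin{equation}\label{B}
B(\nu,\mu)\les T^\eps\min(\nu,\mu)^{s-1-\eps}\|z_\nu\|_X\|v_\mu\|_X .
\end{equation}

\begin{lema}\label{nl}
Let $G=g_I(u)$. Then
\begin{align}
\|\bv^I_\lambda\|_{Y(G)}&\les T^\eps\|v_\lambda\|_X,\label{n1}\\
\lambda^{-1}\|\Box_Gv^I_\lambda\|_2&\les T^\eps\sum_\Lambda\min\Big(\frac\Lambda\lambda,\Big(\frac\Lambda\lambda\Big)^{s+3}\Big)\,y_\Lambda,\label{n2}
\end{align}
where the sum is over dyadic $\Lambda\geq1$. Here $y_\Lambda=\|u_\Lambda\|_X$ in case {\rm(A)}, and $y_\Lambda=\|v_\Lambda\|_X+\Lambda\|z_\Lambda\|_X\|v\|_{X^{s-1}}$ in case {\rm(B)}.
\end{lema}

\begin{proof}
We have $|\partial G|\les\sum_\nu\nu z_\nu^\sharp$, and \eqref{B} gives $\nu B(\nu,\lambda)\les T^\eps\nu^{-\eps}\|v_\lambda\|_X$. This proves \eqref{n1}.

For \eqref{n2}, call $F(z)\partial z$ a coefficient of order $1$, and call $F(z)\partial z\,\partial z$ and $F(z)\nabla\partial z$ coefficients of order $2$. Here $F$ is any smooth function. In both cases $\Box_Gv^I$ is a finite sum of terms $f\,\partial^{2-k}v$ with $f$ of order $k\in\{1,2\}$, and in case (A) only $k=1$ occurs. No second time derivative appears in these terms, because $g_I^{00}$ is constant.

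We decompose $f=f[z]$ by Meyer's telescoping series \cite{Me}:
\[
f=\sum_\nu f^{(\nu)},\qquad f^{(\nu)}=f[z_{\leq\nu}]-f[z_{<\nu}]=\int_0^1\frac d{d\vartheta}f[z_{<\nu}+\vartheta z_\nu]\,d\vartheta .
\]
Each term of a derivative of $f^{(\nu)}$ contains $z_\nu$ or one of its derivatives as a factor. We bound the other factors in $L^\infty$, at a cost of $\nu$ per derivative. Thus
\begin{equation}\label{tel}
|\nabla^jf^{(\nu)}|\les_j\nu^{k+j}z_\nu^\sharp .
\end{equation}
Write $\Lambda=\max(\nu,\mu)$. Using \eqref{tel} with $j=0$ and with $j$ up to an integer larger than $s+2$, we obtain
\begin{equation}\label{piece}
\|P_\lambda(f^{(\nu)}\partial^{2-k}v_\mu)\|_2\les\min\big(1,(\Lambda/\lambda)^{s+2}\big)\,\nu^k\mu^{2-k}B(\nu,\mu).
\end{equation}

It remains to treat $[P_\lambda,G^{\alpha\beta}]\partial_\alpha\partial_\beta v^I_\mu$, in which at least one derivative is spatial. We claim that it is bounded by the sum over $\nu$ of the right side of \eqref{piece} with $k=1$.

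If $\lambda/8\leq\mu\leq8\lambda$, the kernel of the commutator and \eqref{Y} give the bound $\lambda^{-1}\mu^2\|v^\sharp_\mu\|_{Y(G)}\les\sum_\nu\nu\mu B(\nu,\mu)$, as claimed. Otherwise $P_\lambda v_\mu=0$, and only frequencies of $G$ comparable to $\max(\lambda,\mu)$ contribute to $P_\lambda(G\,\nabla\partial v_\mu)$. We may then replace $G$ by the convolution of $\nabla G$ with a kernel of $L^1$ norm $O(\max(\lambda,\mu)^{-1})$. Since $\nabla G$ is a sum of coefficients of order $1$, and $B$ allows translations, the claim follows as in \eqref{piece}.

Finally we sum over the pairs $(\nu,\mu)$ with a given maximum $\Lambda$. By \eqref{B},
\begin{align*}
\sum_{\nu\leq\Lambda}\nu^k\Lambda^{2-k}B(\nu,\Lambda)&\les T^\eps\Lambda^{2-k}\|v_\Lambda\|_X\sum_{\nu\leq\Lambda}\nu^{k-1-\eps}\les T^\eps\Lambda\|v_\Lambda\|_X,\\
\sum_{\mu<\Lambda}\Lambda^k\mu^{2-k}B(\Lambda,\mu)&\les T^\eps\Lambda^k\|z_\Lambda\|_X\sum_{\mu<\Lambda}\mu^{s+1-k-\eps}\|v_\mu\|_X .
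\end{align*}
In case (A) we have $k=1$ and the last sum is $O(1)$. In case (B) it is $O(\Lambda^{2-k}\|v\|_{X^{s-1}})$. Both lines are therefore $O(T^\eps\Lambda y_\Lambda)$, which proves \eqref{n2}.
\end{proof}

Since $s>2$, Schur's test shows that the kernel in \eqref{n2} is bounded on $l^2$ with any weight $\rho$, uniformly in $\rho$. Combining Lemma \ref{nl} with \eqref{en}, we obtain
\begin{equation}\label{close}
\|v\|_\rho\leq C_0\|v[0]\|_\rho+C(R_1)\,T^\eps\|v\|_\rho .
\end{equation}
This holds for every weight in case (A), and for $\rho_\lambda=\lambda^{s-1}$ in case (B). The constant $C_0$ depends only on a bound for $\|u\|_{L^\infty(S)}$.

\subsection{Existence and continuity}
Written for $(u,\partial u)$, \eqref{QW} is a symmetric hyperbolic system. By the classical theory \cite{HKM}, \cite[Chapter 2]{Ma}, smooth data have a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|u[t]\|_{\calH^{s+2}}$ is unbounded on this interval.

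Let $\|u[0]\|_{\calH^s}<R$, and suppose that $\|u\|_{X^s}\leq R_1$ on $[0,T']$ for some $T'<T^*$. By the H\"older bound, $|u(t,x)-u(0,x)|\leq1$ if $T'$ is small in terms of $R_1$. Then $C_0$ depends only on $R$.

Choose $R_1$ large in terms of $R$, and then $T$ small in terms of $R_1$. For $T'\leq T$ the last term in \eqref{close} can be absorbed, so
\begin{equation}\label{tame}
\|u\|_\rho\leq2C_0\|u[0]\|_\rho\qquad\text{for every weight }\rho .
\end{equation}
With $\rho_\lambda=\lambda^s$ this improves our assumption to $\|u\|_{X^s}\leq R_1/2$. By continuity, \eqref{tame} holds for all $T'\leq T$ with $T'<T^*$. With $\rho_\lambda=\lambda^{s+2}$ it shows that $T^*>T$. This proves (i). After decreasing $T$, case (B) of \eqref{close} proves (ii).

For (iii), let $u^{(k)}[0]$ be smooth data in the ball which converge in $\calH^s$. Their high frequency tails are uniformly small. Hence there is a nondecreasing sequence $c_\lambda\to\infty$, with $c_1=1$ and $c_{2\lambda}\leq2c_\lambda$, such that $\sup_k\|u^{(k)}[0]\|_\rho<\infty$ for $\rho_\lambda=c_\lambda\lambda^s$. By \eqref{tame},
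\[
\sup_{k,t}\|P_{>\lambda}u^{(k)}[t]\|_{\calH^s}\les c_\lambda^{-1}.
\]
Together with (ii), this shows that $u^{(k)}[\cdot]$ is a Cauchy sequence in $C([0,T];\calH^s)$. Smooth data are dense, so the solution map has a unique continuous extension to the ball, and the estimates pass to the limit. So does the equation, since multiplication is continuous from $H^s\times H^{s-2}$ and from $H^{s-1}\times H^{s-1}$ to $H^{s-2}$. \qed

\section{The example for Theorem \ref{sharp}}

The construction is standard geometric optics. A ray of $u^2$ moves faster than the waves $u^1$, so it can stay in phase with some of them.

For $f\in C_c^\infty(\R^n\setminus\{0\})$ let
\[
u^1(t,x)=\mathrm{Re}\int e^{i(x\cdot\xi+t|\xi|/2)}f(\xi)\,d\xi .
\]
This solves the first equation in \eqref{ex}, and $\|u^1[0]\|_{\calH^s}\les\|\la\xi\ra^sf\|_{L^2}$. With $e_1=(1,0,\dots,0)$,
\[
\int_0^\delta(\partial_tu^1)(t,te_1)\,dt=\mathrm{Re}\int\frac{i|\xi|}2\,p(\xi)f(\xi)\,d\xi,\qquad p(\xi)=\int_0^\delta e^{it(\xi_1+|\xi|/2)}\,dt .
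\]
We have $|p|\geq\delta/2$ where $|\xi_1+|\xi|/2|\leq1$. For large $\mu$, this region meets the shell $\mu\leq|\xi|\leq2\mu$ in a set of measure $\gtrsim\mu^{n-1}$. Since $s\leq\frac{n+1}2$, it follows that $\la\xi\ra^{-s}|\xi|p\notin L^2$.

Given $L>0$, we can therefore choose $f$ so that $\|u^1[0]\|_{\calH^s}\leq\delta/2$ and
\[
\int_0^\delta(\partial_tu^1)(t,x+te_1)\,dt>2L
\]
at $x=0$. By continuity, the same inequality holds for $x$ in a small ball. Fix this $u^1$, and take a real smooth function $a_0$ supported in that ball with $\|a_0\|_{L^2}=\delta/4$. Let $a$ solve
\[
\partial_ta+\partial_1a=\tfrac12(\partial_tu^1)\,a,\qquad a(0)=a_0 .
\]
Then $\|a(\delta)\|_{L^2}\geq e^L\delta/4$.

The function $U=\lambda^{-s}a\cos(\lambda(x_1-t))$ satisfies
\[
(\partial_t^2-\Delta-\partial_tu^1\,\partial_t)U=\lambda^{-s}\cos(\lambda(x_1-t))\,(\partial_t^2-\Delta-\partial_tu^1\,\partial_t)a .
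\]
As $\lambda\to\infty$, the right side is $O(\lambda^{-1})$ in $L^\infty([0,\delta];H^{s-1})$, and $\|U[t]\|_{\calH^s}\to\|a(t)\|_{L^2}$. Let $u^2$ solve the second equation in \eqref{ex} with $u^2[0]=U[0]$. This is a linear equation with fixed smooth coefficients, so the energy estimate gives $\|u^2[t]-U[t]\|_{\calH^s}=O(\lambda^{-1})$ on $[0,\delta]$. The theorem follows by choosing first $L$ with $e^L\delta/4>\delta^{-1}$, and then $\lambda$ large. \qed

\end{document}
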